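\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sp{\mathbb{S}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\I{\mathcal{I}}
\def\LL{\mathcal{L}}
\def\NN{\mathcal{N}}
\def\les{\lesssim}
\def\la{\langle}
\def\ra{\rangle}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\tri}[1]{\la\!\la #1\ra\!\ra}

\newtheorem{d1}{Definition}
\newtheorem{t1}{Theorem}
\newtheorem{l1}{Lemma}
\newtheorem{p1}{Proposition}
\newtheorem{c1}{Corollary}

\begin{document}

\title[Large data solutions for quasilinear Schr\"odinger equations]
{Large data local solutions for cubic quasilinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru proved that cubic quasilinear Schr\"odinger equations in dimension $n\geq 2$ are locally well-posed for small data in $H^s$, $s>\frac{n+1}2$, and conjectured that the same holds for large nontrapping data. We prove this conjecture, lowering the known large data threshold by a full derivative. The solutions are unique in $L^\infty H^s$, which is new also for small data.
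\end{abstract}

\maketitle

\section{Introduction}

We study the quasilinear Schr\"odinger equation
\begin{equation}\label{E}
\begin{cases}
iu_t+\partial_j(g^{jk}(u)\partial_k u)=F(u,\nabla u),\qquad u:\R\times\R^n\to\C^\ell,\\
u(0)=u_0,
\end{cases}
\end{equation}
where $F$ is a polynomial of degree at most two in $\nabla u,\nabla\bar u$. Writing the principal part in nondivergence form gives the same class of equations. We also consider, for arbitrary $F$, the equation
\begin{equation}\label{Eg}
iu_t+g^{jk}(u,\nabla u)\partial_j\partial_k u=F(u,\nabla u),\qquad u(0)=u_0 .
\end{equation}
The functions $g$ and $F$ are smooth in the real sense, and $g$ is a real symmetric matrix with $c_0\leq g\leq c_0^{-1}$ for some $c_0>0$. The equations are assumed to be cubic: at the origin $g-I$ vanishes to second order and $F$ to third order. No other structure is required.

The main obstruction to solving such equations was identified by Mizohata \cite{m}. First order terms amplify high frequency waves, which travel arbitrarily far in a given time, so their coefficients must be integrated along entire rays. Kenig, Ponce and Vega used local smoothing to construct solutions for regular and localized data, in the semilinear case in \cite{kpv1} and for nontrapping metrics in \cite{kpv2}. For quadratic semilinear equations, Bejenaru and Tataru \cite{bt} showed that large data can be handled in the same rough, translation invariant spaces as small data.

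For quasilinear equations the low regularity theory was developed by Marzuola, Metcalfe and Tataru \cite{mmt1,mmt2,mmt3}. In the cubic case no decay at infinity is needed, and the best large data result is the following.

\begin{t1}[Marzuola--Metcalfe--Tataru \cite{mmt3}]\label{tmmt}
Let $s>\frac{n+3}2$ for \eqref{E}, or $s>\frac{n+5}2$ for \eqref{Eg}. Let $u_0\in H^s$, and assume that all nontrivial bicharacteristics of the initial metric escape to spatial infinity at both ends. Then the problem is locally well-posed. In particular there is a solution in $C([0,T];H^s)$ for some $T>0$.
\end{t1}

Pineau and Taylor \cite{pt} extended this to indefinite metrics. For small data one can go a full derivative lower.

\begin{t1}[Ifrim--Tataru \cite{it}]\label{tit}
Let $n\geq2$. Then \eqref{E} is locally well-posed for small data in $H^s$ if $s>\frac{n+1}2$, and so is \eqref{Eg} if $s>\frac{n+3}2$.
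\end{t1}

Here rough solutions are unique as limits of regular ones. Ifrim and Tataru conjectured that these exponents are generically sharp, and that Theorem~\ref{tit} holds for large data under a nontrapping assumption \cite[Conjectures 4 and 5]{it}. Our goal is to prove the second conjecture.

At this regularity the metric is only H\"older continuous, so we first have to say what nontrapping means. For $\psi\in H^s$ and $\omega\in\Sp^{n-1}$ let
\[
X_\psi(x,\omega)=2g(\psi(x))\omega,\qquad
\Omega_\psi(x,\omega)=-\Pi_\omega\nabla_x[g^{jk}(\psi)]\,\omega_j\omega_k,
\]
where $\Pi_\omega$ projects onto $\omega^\perp$. Up to a time change, this is the Hamilton field of $g^{jk}(\psi)\xi_j\xi_k$ in the variables $x$ and $\omega=\xi/|\xi|$.

\begin{d1}
Let $\psi\in H^s$, $s>\frac{n+1}2$. A ray of $\psi$ is a locally absolutely continuous solution of
$\dot x=X_\psi(x,\omega)$, $\dot\omega=\Omega_\psi(x,\omega)$.
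We call $\psi$ nontrapping if no ray defined on all of $\R$ is bounded.
\end{d1}

The first equation makes $x$ a regular $C^1$ curve. Since $s-1>\frac{n-1}2$, the function $\nabla\psi$ has an $L^2_{loc}$ trace on this curve, and the second equation makes sense. We do not assume that rays are determined by their initial values. For \eqref{Eg} the definition is applied to $\psi=(u_0,\nabla u_0)$. Our main result is

\begin{t1}\label{main}
Let $n\geq2$ and $s>\frac{n+1}2$. The nontrapping data form an open subset of $H^s$. Each of them has a neighbourhood $\mathcal U$ in $H^s$ such that, for some $T>0$, the following hold.

a) For $u_0\in\mathcal U$ the equation \eqref{E} has a solution $u\in C([0,T];H^s)$, and $u(t)$ is nontrapping for all $t$.

b) The solution is unique in $L^\infty(0,T;H^s)$.

c) The map $u_0\mapsto u$ is continuous from $\mathcal U$ to $C([0,T];H^s)$, and
$\|u-\tilde u\|_{L^\infty L^2}\les\|u_0-\tilde u_0\|_{L^2}$.

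d) If $u_0\in\mathcal U\cap H^{s'}$ with $s'>s$, then $u\in C([0,T];H^{s'})$.

The same holds for \eqref{Eg} if $s>\frac{n+3}2$, with $H^1$ in place of $L^2$ in (c).
\end{t1}

Since $0$ is nontrapping, this contains Theorem~\ref{tit}, which is not used in the proof. If $g\equiv I$ it applies to all data. Theorem~\ref{tmmt} is used only to produce very regular solutions for a short time. We do not address the analogous conjecture for indefinite metrics, stated in \cite{ipt}.

As in \cite{bt}, we freeze the part $\phi$ of the data with frequencies below $K$ and put it in the linear equation. The remainder gains a small power of $K$. The difficulty is that the linear estimates must then be essentially independent of $K$. They rely on an escape function, as in Doi's work \cite{doi}, which is usually obtained by integrating along the Hamilton flow. In our setting the available bounds for the derivatives of this flow are exponential in a power of $K$. We avoid differentiating the flow. Instead we maximize over approximate rays, with a penalty for changes of direction. This is modelled on the Lyapunov functions used in the study of chain recurrence, see Fathi and Pageault \cite{fp}. It produces a symbol whose size and $\xi$ derivatives are bounded uniformly in $K$.

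The rough part of the solution is handled with bilinear estimates. These come from the interaction Morawetz identity \cite{ckstt} in the form due to Planchon and Vega \cite{pv}; its use for quasilinear equations is the central idea of \cite{it}. We need a version for two large metrics which are close to each other. When combined with an angular refinement of the Littlewood--Paley decomposition it covers all $n\geq2$ at once, and no Strichartz estimates are required.

\section{Frequency splitting and the perturbative argument}\label{pert}

Until the end of this section we consider only \eqref{E}. Let $\D u=(u,\nabla u)$. We denote by $\Gamma_0$ and $\Gamma_1$ smooth functions with values in real multilinear maps, where $\Gamma_1(0)=0$. They may change from one occurrence to the next. The equation reads
\[
iu_t+\NN(u)=0,\qquad \NN(u)=\partial_j(g^{jk}(u)\partial_ku)+\Gamma_1(u)(\D u,\D u).
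\]
For $s'>\frac{n+1}2$ the usual product and Moser estimates show that $\NN:H^{s'}\to H^{s'-2}$ is continuous, and bounded on bounded sets. All solutions below belong to $L^\infty(0,T;H^s)$, so they are Lipschitz in time with values in $H^{s-2}$. For a pair $U=(U^1,U^2)$, Taylor's formula gives $\NN(U^1)-\NN(U^2)=\LL(U)(U^1-U^2)$, where
\begin{equation}\label{lin}
\begin{split}
\LL(U)v={}&\partial_j(g^{jk}(U^1)\partial_kv)+\nabla\cdot\Gamma_1(U)(\D U,v)\\
&+\Gamma_1(U)(\D U,\nabla v)+\Gamma_0(U)(\D U,\D U,v).
\end{split}
\end{equation}

We use a standard Littlewood--Paley decomposition $v=\sum_{\lambda\geq1}v_\lambda$, $v_\lambda=S_\lambda v$, with radial nonnegative symbols supported in $\{|\xi|\leq2\}$ for $\lambda=1$ and in $\{\lambda/2\leq|\xi|\leq2\lambda\}$ otherwise. For $\lambda\geq2$ we split $S_\lambda$ further into multipliers $S_Q=p_Q(D)$, using the dilates of a fixed finite smooth partition of unity. The supports $Q$ have diameter at most $2^{-10}\lambda$ and are called blocks of frequency $\lambda$. The support of $S_1$ is a single block, the unit block. We set $v_Q=S_Qv$, and choose the partition symmetric, so that $S_Q\bar v=\overline{v_{-Q}}$.

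The blocks $P,Q,Q'$ always have frequencies $\mu,\lambda,\nu$ respectively. We call $P$ and $Q$ \emph{transversal} if their distance is at least $2^{-10}\max(\lambda,\mu)$, or if one of them is the unit block. Blocks whose frequencies differ by a factor of $8$ or more are transversal. For a function $v$ of frequency $\lambda$ we use the envelope
\[
v^\sharp=(k_\lambda*|v|^2)^{\frac12},\qquad k_\lambda(x)=\lambda^n\la\lambda x\ra^{-n-4}.
\]

Fix $0<\sigma<\frac18$ so that $r=\frac{n+1}2+4\sigma$ satisfies $r<s$. Fix also an integer $N>s+3$ and a nontrapping $u_*\in H^r$. Nontrapping is stable:

\begin{p1}\label{stable}
There is $\delta>0$ such that every $\psi$ with $\|\psi-u_*\|_{H^r}\leq\delta$ is nontrapping. Moreover, all rays of $\psi$ defined on $\R$ tend to infinity at both ends.
\end{p1}

For a large dyadic number $K$ and a solution $u$ we set
\[
\phi=S_{\leq K}u_*,\qquad y=u-\phi,\qquad \e=K^{-\sigma}.
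\]
Implicit constants may depend on $u_*,r,N$ and the equation, but \emph{not on $K$}. Constants which also depend on $K$ are denoted by $C_K$. We first take $K$ large. Then we take $T\leq K^{-2}$ so small that $C_KT\leq\e$ for each of the finitely many $C_K$ below.

With $y_{\ll\lambda}=\sum_{\mu\leq2^{-10}\lambda}y_\mu$ we define
\[
g_\lambda=g(\phi+y_{\ll\lambda}),\qquad h_\lambda=g_\lambda-g(\phi),\qquad \LL_0=\LL(\phi,\phi).
\]
Our linear model is the system
\begin{equation}\label{model}
S_Q(i\partial_t+\LL_0)v+\partial_j(h_\lambda^{jk}\partial_kv_Q)=f_Q\qquad\text{for all }Q.
\end{equation}

Let $0\leq\kappa\leq K^{-1}$ and $\tau_\lambda=1+\kappa\lambda$. Only the proof of uniqueness needs $\kappa>0$. A function $v$ localized in a block of frequency $\lambda$ is measured by
\[
[v]^2=\tau_\lambda^2\|v\|_{L^\infty L^2}^2+\I(v).
\]
Here $\I(v)$ is the integral over $[0,T]\times\R^n$ of a nonnegative density, defined in Section~\ref{spaces}. It depends on the solution $u$ but not on $\kappa$. A positive weight $m=(m_\lambda)$ is \emph{admissible} if $m_\lambda\tau_\lambda^{-1/2}$ is nondecreasing and $m_{2\lambda}\leq2^Nm_\lambda$. All constants are uniform in $\kappa$ and $m$. We set
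\begin{gather*}
\|v\|_{H_m}^2=\sum_Qm_\lambda^2\|v_Q\|_{L^2}^2,\qquad
\|v\|_{X_m}^2=\sum_Qm_\lambda^2[v_Q]^2,\\
\|v\|_{Z_m}^2=\sum_Q\lambda^2m_\lambda^2\|v_Q\|_{L^\infty L^2}^2,\qquad
(f,v)_m=\sum_Qm_\lambda^2\iint|f_Q|\,(v_Q^\sharp+v_{-Q}^\sharp)\,dxdt.
\end{gather*}
We never use the triangle inequality for $[\,\cdot\,]$ or $\|\cdot\|_{X_m}$. Since $r>\frac32$, the weight $m^\kappa_\lambda=(K+\lambda)^r/\tau_\lambda$ is admissible.

\begin{d1}
A solution $u$ is $\kappa$-controlled if $\E_\kappa(u)\leq\e^{-1}$, where
\[
\E_\kappa(u)^2=\|y\|_{X_{m^\kappa}}^2=\sum_Q(K+\lambda)^{2r}\big(\|y_Q\|_{L^\infty L^2}^2+\tau_\lambda^{-2}\I(y_Q)\big).
\]
\end{d1}

The rough coefficients are estimated using the following bilinear bound.

\begin{t1}\label{bil}
Let $u,\tilde u$ be $\kappa$-controlled. Let $v,w$ be localized in blocks $Q,P$ with $\mu\leq\lambda$, and let $[v]$, $[w]$ be computed with respect to $u$, $\tilde u$ respectively. If $P$ and $Q$ are transversal then
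\begin{equation}\label{bil1}
\|v^\sharp w^\sharp\|_{L^2_{t,x}}\les\tau_\mu^{-1}\mu^{\frac{n-1}2}\lambda^{-\frac12}[v][w].
\end{equation}
In addition,
\begin{equation}\label{bil2}
\|v^\sharp\|_{L^4_{t,x}}^2\les\tau_\lambda^{-1}\lambda^{\frac{n-1}2}[v]^2 .
\end{equation}
\end{t1}

The main linear result is

\begin{t1}\label{le}
Let $u$ be $\kappa$-controlled and $m$ admissible. If $v$ solves \eqref{model} and $\|v\|_{X_m}+\|v\|_{Z_m}<\infty$, then
\[
\|v\|_{X_m}^2\les\|v(0)\|_{H_m}^2+(f,v)_m+\kappa^2\|v\|_{Z_m}^2 .
\]
\end{t1}

It applies both to solutions and to their differences:

\begin{p1}\label{rem}
a) Let $u$ be $\kappa$-controlled and $m$ admissible. Then $v=y$ solves \eqref{model} with $f_Q=R_Q-S_Q\NN(\phi)$, where
\begin{equation}\label{rembd}
(R,v)_m\les\e\|v\|_{X_m}^2 .
\end{equation}

b) Let $u,\tilde u$ be $0$-controlled. Then $v=u-\tilde u$ solves \eqref{model} with $f_Q=R_Q$, where \eqref{rembd} holds for $m\equiv1$ and $\kappa=0$.
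\end{p1}

The finiteness assumptions are verified using a crude bound.

\begin{l1}\label{crude}
Let $u,\tilde u\in L^\infty H^{s'}$ be solutions, $s'\geq s$, and let $v=y$ or $v=u-\tilde u$. Then
\[
\|v_Q\|_{L^\infty L^2}\leq C\lambda^{-s'},\qquad\I(v_Q)\leq CT\lambda^{2-2s'},
\]
where $C$ depends on $K$ and on the $L^\infty H^{s'}$ norms of the solutions.
\end{l1}

We now deduce Theorem~\ref{main}. Since $\|\NN(\phi)\|_{H_m}\leq C_Km_1$, the above results show that a $\kappa$-controlled solution $u\in L^\infty H^{s'}$ satisfies
\begin{equation}\label{apr}
\|y\|_{X_m}\les\|y(0)\|_{H_m}+C_KTm_1+\kappa\|y\|_{Z_m}
\end{equation}
for each admissible $m$ with $\sum m_\lambda^2\lambda^{2-2s'}<\infty$. If $\kappa=0$ we may apply this to $\min(m_\lambda,M)$ and let $M\to\infty$. Hence $0$-controlled solutions satisfy
\begin{equation}\label{apr2}
\|y\|_{L^\infty H_m}\les\|y(0)\|_{H_m}+\e m_1
\end{equation}
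for all admissible $m$. Two such solutions also satisfy
\begin{equation}\label{lip}
\|u-\tilde u\|_{L^\infty L^2}\les\|u(0)-\tilde u(0)\|_{L^2}.
\end{equation}

\emph{Regular solutions.} Let $\mathcal U=\{u_0\in H^s:\|u_0-u_*\|_{H^r}<K^{-r}\}$. As $u_*-\phi$ has frequencies at least $K$, we have
\begin{equation}\label{data}
\|u_0-\phi\|_{H_{m^0}}\les1,\qquad u_0\in\mathcal U.
\end{equation}
For $u_0\in\mathcal U\cap H^\infty$, Proposition~\ref{stable} and Theorem~\ref{tmmt} give a maximal solution $u\in C([0,T_1);H^{N-1})$. Consider $\E_0(u)$ on $[0,T']$, where $T'<T_1$ and $T'\leq T$. By Lemma~\ref{crude} and dominated convergence it is continuous in $T'$, and by \eqref{data} it is $O(1)$ at $T'=0$. By \eqref{apr}, the bound $\E_0(u)\leq\e^{-1}$ implies $\E_0(u)\les1$. Thus for large $K$ the solution is $0$-controlled on all these intervals.

Now \eqref{apr2} with $m_\lambda=\lambda^r$ gives
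\begin{equation}\label{close}
\|u(t)-u_*\|_{H^r}\les\|u_*-\phi\|_{H^r}+\e,
\end{equation}
so the left side is at most $\delta$ if $K$ is large. Taking $m_\lambda=\lambda^N$ we see that $u$ is bounded in $H^N$. If $T_1\leq T$, then $u(t)$ converges in $H^{N-1}$ as $t\to T_1$. Proposition~\ref{stable} and Theorem~\ref{tmmt} apply to the limit, which contradicts maximality. Hence $T_1>T$.

\emph{Rough solutions and continuity.} A convergent sequence in $H^s$ is bounded in $H_m$ for some weight $m_\lambda=\lambda^sc_\lambda$ with $c_\lambda\uparrow\infty$ and $c_{2\lambda}\leq2c_\lambda$. This weight is admissible for $\kappa=0$. Approximate $u_0\in\mathcal U$ in $H^s$ by regular data. The corresponding solutions are bounded in $L^\infty H_m$ by \eqref{apr2}, and converge in $C([0,T];L^2)$ by \eqref{lip}. Therefore they converge in $C([0,T];H^s)$. The limit is a solution, and \eqref{apr2}, \eqref{lip} and \eqref{close} remain valid. Applying the same argument to an arbitrary convergent sequence in $\mathcal U$ completes the proof of (a) and (c).

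\emph{Uniqueness.} Let $u\in L^\infty H^s$ be any solution with nontrapping data, and take $u_*=u(0)$. By Lemma~\ref{crude}, dominated convergence and \eqref{data}, we can shorten the time interval so that $\E_{1/K}(u)\les1$. Since $\kappa\lambda\leq\tau_\lambda$, it follows that $\kappa\|y\|_{Z_{m^\kappa}}\les1$ for every $\kappa$. For $\kappa>0$ we have $m^\kappa_\lambda=O(\lambda^{r-1})$, so \eqref{apr} applies and gives
\[
\E_\kappa(u)\leq\e^{-1}\quad\Longrightarrow\quad\E_\kappa(u)\les1 .
\]
Also $\E_{\kappa/2}(u)\leq2\E_\kappa(u)$. By induction $\E_\kappa(u)\les1$ for all $\kappa=2^{-j}K^{-1}$, and by monotone convergence $u$ is $0$-controlled. Hence, by \eqref{lip}, two solutions with the same nontrapping data agree for a short time. The solution in (a) is nontrapping at all times, so (b) follows.

\emph{Higher regularity.} The construction requires only that $u_*\in H^r$, and $\mathcal U$ is defined by an $H^r$ ball. We apply it with $s'$ in place of $s$ at each point of $u([0,T])$, which is compact in $H^r$. Finitely many of the balls cover this set. By uniqueness, $H^{s'}$ regularity then propagates in time steps of a fixed length. This proves (d).

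Finally, if $u$ solves \eqref{Eg} then $(u,\nabla u)$ solves a cubic system of the form \eqref{E} with the same metric. Uniqueness and all the a priori bounds therefore carry over. Regular solutions are supplied by Theorem~\ref{tmmt} for \eqref{Eg} itself, and the rest of the argument is unchanged.

\section{The function spaces}\label{spaces}

If $v$ has frequency $\lambda$, then the reproducing formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{env}
\lambda^{-j}|\nabla^jv(x+z)|+v^\sharp(x+z)\les\la\lambda z\ra^{n+4}v^\sharp(x).
\end{equation}
We also have $\|v^\sharp\|_{L^2}\approx\|v\|_{L^2}$ and $\|v^\sharp\|_{L^\infty}\les\lambda^{n/2}\|v\|_{L^2}$, as well as $k_\lambda*k_\mu\les k_\mu$ for $\mu\leq\lambda$.

We write $\A_\lambda$ for any convolution with a positive measure against which $\la\lambda z\ra^j$ has integral $O_j(1)$ for all $j$. This includes the identity. By \eqref{env}, if $f\geq0$ and $W$ is a product of envelopes of frequencies $\les\lambda$, then
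\begin{equation}\label{av}
\int(\A_\lambda f)W\,dx\les\int fW\,dx .
\end{equation}
If $f=f_{lo}+f_{hi}$ is a smooth splitting at a frequency comparable to $\lambda$, then Taylor's formula gives
\begin{equation}\label{hi}
|f_{lo}|\les\A_\lambda|f|,\qquad |f_{hi}|\les\lambda^{-j}\A_\lambda|\nabla^jf| .
\end{equation}

The large coefficients are dominated by the weight
\[
\beta=\sum_{\mu\leq K}\mu^{2+\sigma}\big((S_\mu u_*)^\sharp\big)^2 .
\]
Since $\sum_{\mu\leq K}\mu(S_\mu u_*)^\sharp\les\sqrt\beta$, it satisfies
\begin{equation}\label{beta}
|\nabla^j\D\phi|\les K^j\sqrt\beta,\qquad|\nabla^j\beta|\les K^j\beta,\qquad\beta\les K,
\end{equation}
and $k_\lambda*\beta\les\beta$ for $\lambda\geq K$. The rough coefficients are dominated by
\[
d=\sum_P(K+\mu)y_P^\sharp,\qquad d_\lambda=\sum_{P:\,\mu\leq\lambda/16}(K+\mu)y_P^\sharp .
\]
We set $V_\lambda=\lambda\beta+\lambda d_\lambda^2+d^2$ and $L_\lambda=i\partial_t+\partial_jg_\lambda^{jk}\partial_k$. For $v$ localized in a block of frequency $\lambda$, and Lipschitz in time with values in $L^2$, we define
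\[
\I(v)=\int_0^T\!\!\int_{\R^n}V_\lambda(v^\sharp)^2+|L_\lambda v|\,v^\sharp\,dxdt .
\]

\begin{proof}[Proof of Lemma~\ref{crude}]
The first bound is clear. Since $v_t\in L^\infty H^{s'-2}$ and $|\nabla g_\lambda|\leq C\lambda$, we have $\|L_\lambda v_Q\|_{L^\infty L^2}\leq C\lambda^{2-s'}$. The terms in $d$ with $\mu\leq\lambda$ add up to at most $C\lambda^{1/2}$ in $L^\infty$. The others add up to at most $C\lambda^{1-r}$ in $L^\infty L^2$, and for these we put $v_Q^\sharp$ in $L^\infty$. Thus $\int V_\lambda(v_Q^\sharp)^2dx\leq C\lambda^2\|v_Q\|_{L^2}^2$.
\end{proof}

From here on all solutions are $\kappa$-controlled. Since $\e^{-1}(K+\mu)^{-4\sigma}\leq\e\mu^{-\sigma}$, this implies
\begin{equation}\label{small}
(K+\mu)^{\frac{n+1}2}[y_P]\leq\e\mu^{-\sigma}\tau_\mu,\qquad\sum_P\|y_P^\sharp\|_{L^\infty}\les\e .
\end{equation}
Theorem~\ref{bil} will be used in the following form.

\begin{c1}\label{cor}
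Let $v$ be localized in $Q$, with $[v]$ computed with respect to any $\kappa$-controlled solution. If $P$ is transversal to $Q$ then
\begin{equation}\label{c1}
(K+\mu)\|y_P^\sharp v^\sharp\|_{L^2_{t,x}}\les\e\mu^{-\sigma}\lambda^{-\frac12}[v].
\end{equation}
If in addition $\mu\geq\lambda$, then
\begin{equation}\label{c2}
(K+\mu)\|y_P^\sharp v^\sharp\|_{L^2_{t,x}}\les\e\mu^{-\sigma-\frac12}(\tau_\mu/\tau_\lambda)^{\frac12}[v].
\end{equation}
Moreover, with all norms in $L^2_{t,x}$,
\begin{equation}\label{c3}
\begin{gathered}
\|\sqrt\beta\,v^\sharp\|\leq\lambda^{-\frac12}[v],\qquad\|d\,v^\sharp\|\les\e\lambda^{-\sigma}[v],\\
\|d_\lambda v^\sharp\|+\sum_P\|y_P^\sharp v^\sharp\|\les\e\lambda^{-\frac12}[v].
\end{gathered}
\end{equation}
\end{c1}

\begin{proof}
For $\mu\leq\lambda$, \eqref{c1} follows from \eqref{bil1} and \eqref{small}. For $\mu\geq\lambda$ these give the constant
$\e\mu^{-\sigma-\frac12}(\lambda/\mu)^{\frac{n-1}2}\tau_\mu/\tau_\lambda$.
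As $\tau_\mu/\tau_\lambda\leq\mu/\lambda$ and $n\geq2$, we obtain \eqref{c2} and then \eqref{c1}. There are $O(1)$ blocks $P$ which are not transversal to $Q$. They have $\mu\approx\lambda$ and do not occur in $d_\lambda$. For these, \eqref{bil2} and \eqref{small} give $(K+\mu)\|y_P^\sharp v^\sharp\|\les\e\lambda^{-\sigma}[v]$. Summing in $P$ proves \eqref{c3}, whose first part holds by definition.
\end{proof}

We also need pointwise bounds for the metric.

\begin{l1}\label{coef}
We have
\begin{gather}
K|h_\lambda|+|\nabla h_\lambda|\les(\sqrt\beta+d_{\lambda/16})\,d_{\lambda/16},\label{g1}\\
\lambda|\nabla g_\lambda|+|\nabla g_\lambda|^2+|\nabla^2g_\lambda|+|\partial_tg_\lambda|\les\A_\lambda V_\lambda+C_K,\label{g2}\\
|g_\lambda(x)-g_\lambda(x')|^2\les|x-x'|^2\big(V_\lambda(x)+V_\lambda(x')\big).\label{g3}
\end{gather}
\end{l1}

\begin{proof}
The bound \eqref{g1} and the spatial part of \eqref{g2} follow from the chain rule and $g'(0)=0$. For $f$ of frequency $\mu$, \eqref{env} gives
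\[
|f(x)-f(x')|\les\mu|x-x'|(f^\sharp(x)+f^\sharp(x')).
\]
Summing over the pieces of $\phi+y_{\ll\lambda}$ we get \eqref{g3}.

It remains to consider $\partial_tg_\lambda=g'(\phi+y_{\ll\lambda})\,iS_{\ll\lambda}\NN(u)$, which vanishes unless $\lambda\geq2^{10}$. In $\NN(u)$ we split $g(u)$ into $g_{lo}=S_{\ll\lambda}g(u)$ and $g_{hi}$. By \eqref{hi} and the Cauchy--Schwarz inequality, the contributions of $g_{hi}$ and of $\Gamma_1(u)(\D u,\D u)$ are $O(\A_\lambda|\D u|^2)$. In $S_{\ll\lambda}(g_{lo}\nabla u)$ only $\phi$ and the $y_P$ with $\mu\leq2^{-7}\lambda$ contribute to the factor $\nabla u$. Hence
\[
|S_{\ll\lambda}\NN(u)|\les\lambda\A_\lambda(\sqrt\beta+d_\lambda)+\A_\lambda(\beta+d^2).
\]
We conclude using $|g'(\phi+y_{\ll\lambda})|\les\min(1,\sqrt\beta+d_\lambda)$.
\end{proof}

\section{Nontrapping and the escape function}

Here we prove Proposition~\ref{stable} and construct the escape function. Suppose that a curve $x:J\to\R^n$ satisfies
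\begin{equation}\label{frost}
|\{t\in J:|x(t)-x_0|\leq\rho\}|\leq L\rho\qquad\text{for all }x_0\in\R^n,\ \rho>0.
\end{equation}
Then $\int_Jk_\mu(x(t)-x_0)\,dt\les L\mu^{n-1}$, and therefore
\begin{equation}\label{trace}
\int_J\sum_\mu\mu^{2+\sigma}(\psi_\mu^\sharp)^2(x(t))\,dt\les L\|\psi\|_{H^r}^2 .
\end{equation}
In particular the trace $\D\psi(x(t))=\sum\D\psi_\mu(x(t))$ has $L^2(J)$ norm $\les L^{1/2}\|\psi\|_{H^r}$, and $\int_J\beta(x(t))\,dt\les L$.

A \emph{$\delta$-path} for $\psi$ is an absolutely continuous map $\gamma=(x,\omega)$ from a compact interval $J$ to $\R^n\times\Sp^{n-1}$ with $\|\dot x-X_\psi(\gamma)\|_{L^\infty}<\delta$. Its \emph{defect} is
\[
\operatorname{def}(\gamma)=\int_J|\dot\omega-\Omega_\psi(\gamma)|\,dt .
\]
We call a subinterval \emph{straight} if the oscillation of $\omega$ on it is at most $\eta=c_0^2/4$. If $\delta\leq c_0/2$, then on a straight interval $\dot x\cdot\omega_0\geq c_0$ for a fixed unit vector $\omega_0$, so \eqref{frost} holds there with $L=2/c_0$. Since $J$ is a finite union of straight intervals, the defect is well defined.

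\begin{l1}\label{paths}
There are $\delta,L>0$ such that \eqref{frost} holds for every $\delta$-path of defect at most $\delta$, for every $\psi$ with $\|\psi-u_*\|_{H^r}\leq\delta$.
\end{l1}

\begin{proof}
We have $|\Omega_\psi|\les|\psi||\nabla\psi|$. By \eqref{trace}, on a straight interval $J'$ this gives
\begin{equation}\label{om}
\|\Omega_\psi(\gamma)\|_{L^2(J')}\les1 .
\end{equation}
Let $\chi_R(x)=\chi_1(x/R)$ be a smooth cutoff which equals $1$ for $|x|\geq R$ and $0$ for $|x|\leq R/2$. If also $|x|\geq R\geq1$ on $J'$, then \eqref{trace} gives
\[
\|\Omega_\psi(\gamma)\|_{L^1(J')}\les\|\chi_R\psi\|_{H^r}\|\psi\|_{H^r}\les\|\chi_Ru_*\|_{H^r}+\delta .
\]
Hence we can fix $t_0$ small and $R$ large so that the following holds for all small $\delta$: if $J'$ is straight, and either $|J'|\leq t_0$ or $|x|\geq R$ on $J'$, then $\omega$ oscillates by at most $\eta/2$ on $J'$. By continuity in the right endpoint, \emph{all} intervals of these two kinds are straight.

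An excursion outside the ball $\{|x|\leq R\}$ which returns to it thus lasts at most $2R/c_0$. So between its first and last visits to this ball, the path stays in a fixed larger ball. We claim that for small $\delta$ the time between these visits is uniformly bounded. Then $J$ is the union of a bounded number of straight intervals, and the lemma follows.

If the claim fails, there are $\delta_k\to0$, $\psi_k\to u_*$ in $H^r$, and uniformly bounded $\delta_k$-paths $\gamma_k=(x_k,\omega_k)$ for $\psi_k$ on $[-k,k]$, with defect at most $\delta_k$. The $x_k$ are uniformly Lipschitz, and
\begin{equation}\label{omk}
\omega_k(t)=\omega_k(0)+\int_0^t\Omega_{\psi_k}(\gamma_k)\,dt'+O(\delta_k).
\end{equation}
By \eqref{om} the integrals are locally bounded in $C^{1/2}$. A subsequence of $\gamma_k$ therefore converges locally uniformly to a bounded curve $\gamma=(x,\omega)$ with $\dot x=X_{u_*}(\gamma)$. On each compact interval, $x_k$ and $x$ satisfy \eqref{frost} with a uniform constant. Approximating $u_*$ in $H^r$ by smooth functions and using \eqref{trace}, we see that $\nabla\psi_k(x_k)\to\nabla u_*(x)$ in $L^2_{loc}$. Thus we can pass to the limit in \eqref{omk}. Then $\gamma$ is a bounded ray of $u_*$ on $\R$, a contradiction.
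\end{proof}

Rays are $\delta$-paths with zero defect. They have bounded speed and, by the lemma, spend a finite time in each ball. This proves Proposition~\ref{stable}.

Let $p=g^{jk}(\phi)\xi_j\xi_k$ and $H_p=\partial_\xi p\cdot\partial_x-\partial_xp\cdot\partial_\xi$.

\begin{p1}\label{escape}
For large $K$ there is a smooth real function $q(x,\xi)$, defined for $\xi\neq0$ and homogeneous of degree zero, such that
\[
H_pq\geq\beta|\xi|,\qquad|\partial_x^\alpha\partial_\xi^{\alpha'}q|\leq C_{\alpha,\alpha'}K^{|\alpha|}|\xi|^{-|\alpha'|}\quad\text{for all }\alpha,\alpha',
\]
with constants independent of $K$.
\end{p1}

\begin{proof}
For large $K$, Lemma~\ref{paths} applies to $\psi=\phi$. By \eqref{trace} there is $L_1$, independent of $K$, such that $\int_\gamma\beta\,dt\leq L_1$ for $\delta$-paths of defect at most $\delta$. Cutting an arbitrary $\delta$-path into such pieces gives
\[
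\Theta(\gamma):=\int_\gamma\beta\,dt-L_1\delta^{-1}\operatorname{def}(\gamma)\leq L_1 .
\]
Let $q_0(x,\omega)$ be the supremum of $\Theta(\gamma)$ over all $\delta$-paths ending at $(x,\omega)$, including the trivial one. Then $0\leq q_0\leq L_1$. By concatenation, each $\delta$-path on $[t_1,t_2]$ satisfies
\begin{equation}\label{dyn}
q_0(\gamma(t_2))-q_0(\gamma(t_1))\geq\Theta(\gamma).
\end{equation}
For $z\in\R^n$ and $O\in SO(n)$ let $\gamma^{z,O}=(x+z,O\omega)$. If $\gamma$ is a $\delta$-path then so is $\gamma^{z,O}$ for $(z,O)$ near $(0,I)$, and $\Theta(\gamma^{z,O})$ is continuous in $(z,O)$. Hence $q_0$ is lower semicontinuous, and in particular measurable.

By \eqref{beta} we have $|\nabla g(\phi)|\les\beta\les K$ and $|\nabla^2g(\phi)|\les K\beta$, where the derivatives are taken in $x$. Let $\gamma$ be a ray of $\phi$, and let $|z|\leq\rho/K$ and $|O-I|\leq\rho$ with $\rho\leq1$. Then
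\begin{gather*}
|\dot x-X_\phi(\gamma^{z,O})|\les\rho,\qquad|O\dot\omega-\Omega_\phi(\gamma^{z,O})|\les\rho\beta(x),\\
|\beta(x+z)-\beta(x)|\les\rho\beta(x).
\end{gather*}
We can therefore fix $\rho$, independently of $K$, so that $\gamma^{z,O}$ is a $\delta$-path with $\Theta(\gamma^{z,O})\geq\frac12\int_\gamma\beta\,dt$. Define
\[
q(x,\xi)=2\iint q_0\big(x+K^{-1}z,O\xi/|\xi|\big)\,\chi(z,O)\,dz\,dO,
\]
where $\chi$ is a fixed smooth probability density on $\R^n\times SO(n)$ supported in $\{|z|\leq\rho,\ |O-I|\leq\rho\}$. This is a convolution on the group $\R^n\times SO(n)$, which acts transitively on $\R^n\times\Sp^{n-1}$. All derivatives can be placed on $\chi$, and the symbol bounds follow from $0\leq q_0\leq L_1$. Averaging \eqref{dyn} shows that $q$ increases by at least $\int_\gamma\beta\,dt$ along each ray. This is the bound for $H_pq$.
\end{proof}

\section{Linear estimates}

In this section we prove Theorem~\ref{le}. Let $\Delta_0=\partial_jg^{jk}(\phi)\partial_k$. By \eqref{lin},
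\[
\LL_0v=\Delta_0v+B^j\partial_jv+\tilde B^j\partial_j\bar v+\text{terms of order zero}.
\]
The coefficients are independent of time and their derivatives are bounded by $C_K$. The matrices $B,\tilde B$ have the form $\Gamma_1(\phi)\D\phi$, so they are $O(\beta)$. We set
\[
\mathcal S=\sum_Q\lambda m_\lambda^2\iint\beta(v_Q^\sharp)^2dxdt,\qquad
\mathcal F=\|v(0)\|_{H_m}^2+(f,v)_m+\e\|v\|_{X_m}^2 .
\]
Since $C_KT\leq\e$, any error of size $C_K\|v(t)\|_{H_m}^2$ has time integral $O(\mathcal F)$.

\medskip
\emph{Step 1: reduction to a bound for $\mathcal S$.} By \eqref{model},
\[
L_\lambda v_Q=f_Q-(S_Q\LL_0-\Delta_0S_Q)v .
\]
We apply the symbolic calculus to the last term. Its principal part is a finite sum of terms $c(x)\lambda\tilde p_Q(D)v$ and $c(x)\lambda\tilde p_Q(D)\bar v$, where $|c|\les\beta$ and $\tilde p_Q$ is a bump function adapted to $Q$. These are $O(\lambda\beta\sum_{\nu\approx\lambda}v_{Q'}^\sharp)$. The remainder, acting on frequency $\nu$, has $L^2$ norm at most $C_K\min(\lambda/\nu,\nu/\lambda)^{N+1}$. Using also \eqref{c3} for the terms in $V_\lambda$, we obtain
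\[
\sum_Qm_\lambda^2\I(v_Q)\les\mathcal S+\mathcal F .
\]
The energy identity for $L_\lambda$ gives $\|v_Q\|_{L^\infty L^2}^2\les\|v_Q(0)\|_{L^2}^2+\I(v_Q)$. Hence
\[
\|v\|_{X_m}^2\les\mathcal S+\mathcal F+\kappa^2\|v\|_{Z_m}^2 .
\]
It remains to prove that $\mathcal S\les\mathcal F$, as $\e\|v\|_{X_m}^2$ can then be absorbed on the left.

\medskip
\emph{Step 2: the energy.} Let $a=e^{-C_0q}$, with $q$ from Proposition~\ref{escape} and with $C_0$ large but independent of $K$. Let $\chi$ be a real radial bump function, supported away from the origin, which equals $1$ for $\frac14\leq|\xi|\leq4$. Let $A_\lambda$ and $M_\lambda$ be the operators with Weyl symbols
\[
a\chi(\xi/\lambda),\qquad -iap^{-1}\tilde B^j\xi_j\,\chi(\xi/\lambda).
\]
The role of $M_\lambda$ is to cancel the term $\tilde B^j\partial_j\bar v$, as in Chihara's diagonalization \cite{ch}. For $\lambda\geq K$, integration by parts in $\xi$ shows that the kernels of
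\begin{equation}\label{ker}
A_\lambda,\quad K^{-1}[\nabla,A_\lambda],\quad K^{-1}\lambda^{1-j}\nabla^jM_\lambda,\quad K^{-1}\lambda^{1-j}\nabla^jM_\lambda^*\qquad(j=0,1)
\end{equation}
are $O(\lambda^n\la\lambda(x-x')\ra^{-l})$ for every $l$, uniformly in $K$. Set
\begin{gather*}
A=\sum_{Q:\,\lambda\geq K'}m_\lambda^2S_QA_\lambda S_Q,\qquad M=\sum_{Q:\,\lambda\geq K'}m_\lambda^2S_QM_\lambda S_Q,\\
E(t)=\Re\la Av+M\bar v,v\ra .
\end{gather*}
Since $a\gtrsim1$, G\aa rding's inequality and \eqref{ker} allow us to choose $K'\geq K$, depending on $K$, so that
\begin{equation}\label{pos}
0\leq E(t)\les\|v(t)\|_{H_m}^2 .
\end{equation}
We differentiate $E$ using
\begin{equation}\label{vt}
\partial_tv_Q=iS_Q\LL_0v+i\partial_j(h_\lambda^{jk}\partial_kv_Q)-if_Q .
\end{equation}
We may assume that $(f,v)_m<\infty$. Then the finiteness of the $X_m$ and $Z_m$ norms justifies summing in $Q$.

\medskip
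\emph{Step 3: the rough terms.} By \eqref{ker}, the contribution of $f_Q$ to $E(T)-E(0)$ is $O((f,v)_m)$. For the second term in \eqref{vt}, the self-adjointness of $A_\lambda$ gives
\[
\begin{split}
2\Re\la i\partial_j(h_\lambda^{jk}\partial_kv_Q),A_\lambda v_Q\ra={}&-\la i[A_\lambda,h_\lambda^{jk}]\partial_kv_Q,\partial_jv_Q\ra\\
&-2\Re\la ih_\lambda^{jk}\partial_kv_Q,[\partial_j,A_\lambda]v_Q\ra .
\end{split}
\]
In the kernel of the first commutator we write $h_\lambda(x')-h_\lambda(x)$ as the integral of $\nabla h_\lambda$ over a segment. In the terms containing $M_\lambda$ we integrate by parts once. By \eqref{ker}, \eqref{env} and \eqref{av}, the total contribution is at most a constant times
\[
\sum_Q\lambda m_\lambda^2\iint(K|h_\lambda|+|\nabla h_\lambda|)(v_Q^\sharp)^2dxdt .
\]
This is $O(\e\|v\|_{X_m}^2)$ by \eqref{g1} and \eqref{c3}.

\medskip
\emph{Step 4: the smooth terms.} Let $\varpi(\xi)=\sum_Qm_\lambda^2p_Q(\xi)^2$. Then $\varpi\approx m_\lambda^2$ at frequency $\lambda$, and $|\partial^\alpha\varpi|\les\varpi\la\xi\ra^{-|\alpha|}$. We use the $S_{1,0}$ calculus with the weights $\varpi\la\xi\ra^j$, and allow the symbol seminorms to depend on $K$. Up to $O(C_K\|v\|_{H_m}^2)$, the first term in \eqref{vt} contributes to $E'(t)$ the expression
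\[
\begin{split}
&\la i[A,\Delta_0]v,v\ra+2\Re\la iAB^j\partial_jv,v\ra\\
&\qquad+\Re\la(2iA\tilde B^j\partial_j-iM\Delta_0-i\Delta_0M)\bar v,v\ra .
\end{split}
\]
At high frequency $A$ and $M$ have principal symbols $\varpi a$ and $-i\varpi ap^{-1}\tilde B^j\xi_j$. So the principal symbol in the second line vanishes, and that line is $O(C_K\|v\|_{H_m}^2)$. The first line has the Hermitian principal symbol
\[
H_p(\varpi a)-\varpi a\,(B^j+B^{j*})\xi_j\leq(C-C_0)\,\varpi a\beta|\xi| .
\]
Here we used $H_pq\geq\beta|\xi|$ and $|H_p\varpi|\les\varpi\beta|\xi|$, and $C$ depends on neither $C_0$ nor $K$. We take $C_0=C+1$.

The operator $\sum_Q\lambda m_\lambda^2S_Q\beta S_Q$ has principal symbol $O(\varpi\beta\la\xi\ra)$. We add a small multiple of it and use the sharp G\aa rding inequality for systems \cite[Theorem 18.6.14]{ho}: a nonpositive Hermitian symbol of weight $\varpi\la\xi\ra$ has quadratic form at most $C_K\|v\|_{H_m}^2$. The contribution of the smooth terms to $E'(t)$ is therefore at most
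\[
-c\sum_Q\lambda m_\lambda^2\int\beta|v_Q|^2dx+C_K\|v\|_{H_m}^2,
\]
with $c>0$ independent of $K$.

Integrating in time and using \eqref{pos} and Step 3, we get
\[
\sum_Q\lambda m_\lambda^2\iint\beta|v_Q|^2dxdt\les\mathcal F .
\]
For $\lambda\geq K$ we may replace $|v_Q|$ by $v_Q^\sharp$, because $k_\lambda*\beta\les\beta$. The part of $\mathcal S$ with $\lambda<K$ is at most $C_KT\|v\|_{X_m}^2$. Thus $\mathcal S\les\mathcal F$, and Theorem~\ref{le} is proved.

\section{Bounds for the perturbative terms}

Here we prove Proposition~\ref{rem}. Put $U_\nu=(\phi+y_{\leq\nu},\phi+y_{<\nu})$ in case (a), and $U_\nu=(u,\tilde u)$ in case (b). Then $\sum_\nu\LL(U_\nu)v_\nu$ converges in $H^{r-2}$ to $\NN(u)-\NN(\phi)$, respectively to $\NN(u)-\NN(\tilde u)$. Hence \eqref{model} holds with $R_Q=-\sum_{Q'}R_{Q,Q'}$, where
\[
R_{Q,Q'}=S_Q(\LL(U_\nu)-\LL_0)v_{Q'}-\partial_j(h_\lambda^{jk}\partial_kS_Qv_{Q'}).
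\]
In case (b) we let $y_P^\sharp$ stand for $y_P^\sharp+\tilde y_P^\sharp$ in the pointwise bounds below, and similarly for $d$. Corollary~\ref{cor} covers both summands.

Let $w=v_Q$ or $w=v_{-Q}$, and set
\[
\Lambda=\max(\lambda,\nu),\qquad\Lambda_0=\min(\lambda,\nu),\qquad\theta=(\Lambda_0/\Lambda)^\sigma(\tau_\Lambda/\tau_{\Lambda_0})^{\frac12}.
\]
We will show that
\begin{equation}\label{rqq}
\iint|R_{Q,Q'}|\,w^\sharp dxdt\les\e\theta\,[v_{Q'}][w],
\end{equation}
and that in case (a), if $\lambda\geq32\nu$, then $\theta$ can be replaced by $(\nu/\lambda)^{N+1}$. With this replacement the assumptions on $m$ give $\theta m_\lambda/m_\nu\les(\Lambda_0/\Lambda)^\sigma$ in all cases. Then \eqref{rembd} follows from Schur's test.

We first describe the coefficients. Let $U=U_\nu$, $\Phi=(\phi,\phi)$ and $Y=U-\Phi$. Then
\[
(\LL(U)-\LL_0)v=\partial_j(h^{jk}\partial_kv)+\partial_j(b_1^jv)+b_2^j\partial_jv+cv,
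\]
where $h=g(U^1)-g(\phi)$ and $b_1,b_2,c$ act real linearly. Each of $b_1$, $b_2$, $\nabla h$ has the form
\begin{equation}\label{b}
b=\Gamma_1(U)\D Y+b',\qquad b'=\Gamma_0(\Phi,Y)(Y,\D\Phi).
\end{equation}
The coefficient $c$ is a sum of functions $\Gamma_0(\Phi,Y)$ applied to $(\D Y,\D Y)$, $(\D\Phi,\D Y)$ and $(Y,\D\Phi,\D\Phi)$. Since $K|Y|+|\nabla Y|\les d$, \eqref{beta} gives
\begin{equation}\label{bc}
|b'|\les\sqrt\beta\sum_Py_P^\sharp,\qquad|\nabla b'|+|c|\les(\sqrt\beta+d)\,d .
\end{equation}

For a coefficient $f$ let $\tri f$ be the best constant in
\[
\iint|\tilde S_Q(fv')|\,w^\sharp dxdt\leq\tri f\,[v_{Q'}][w].
\]
Here $\tilde S_Q$ is $S_Q$ or $\lambda^{-1}\partial_jS_Q$, and $v'$ is any function with frequencies in $Q'\cup-Q'$ and $|v'|\leq v_{Q'}^\sharp$. By \eqref{env}, translating $f$ by $z$ increases $\tri f$ by at most a factor $C\la\Lambda z\ra^{2n+8}$. If $\Lambda\geq32\Lambda_0$ then only the frequencies $\Lambda/4\leq|\xi|\leq4\Lambda$ of $f$ contribute. That part of $f$ is $\Lambda^{-j}$ times a convolution of $\nabla^jf$ with a rescaled Schwartz kernel. Thus
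\begin{equation}\label{gain}
\tri f\les\Lambda^{-j}\tri{\nabla^jf}\qquad\text{if }\Lambda\geq32\Lambda_0 .
\end{equation}
Further, \eqref{av}, \eqref{c3} and the Cauchy--Schwarz inequality show that
\begin{equation}\label{T0}
|f|\les d\,\A_\Lambda(\sqrt\beta+d)\quad\Longrightarrow\quad\tri f\les\e(\lambda\nu)^{-\sigma}\leq\e\min(1,\theta).
\end{equation}
The next lemma recovers a full derivative.

\begin{l1}\label{T1}
Assume that $|\Gamma|\les\sqrt\beta+\sum_Py_P^\sharp$ and $|\nabla\Gamma|\les\sqrt\beta+d$. Let $G=\sum_PG_P$, where $G_P$ has frequencies in $P\cup-P$ and $|G_P|\les(K+\mu)y_P^\sharp$. Then
\[
\tri{\Gamma G}\les\e\theta\Lambda^{-1}.
\]
\end{l1}

\begin{proof}
Split $\Gamma=\Gamma_{lo}+\Gamma_{hi}$, where $\Gamma_{lo}$ has frequencies $|\xi|\leq\Lambda/100$. The contribution of $\Gamma_{hi}$ is acceptable by \eqref{hi} and \eqref{T0}. By \eqref{hi}, \eqref{av} and \eqref{c3},
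\begin{equation}\label{glo}
\|\Gamma_{lo}v_{Q'}^\sharp\|_{L^2_{t,x}}\les\nu^{-\frac12}[v_{Q'}],\qquad\|\Gamma_{lo}w^\sharp\|_{L^2_{t,x}}\les\lambda^{-\frac12}[w].
\end{equation}
Let $Q''=\pm Q$ be the block of $w$. The term $\Gamma_{lo}G_P$ contributes only if, for some choice of signs,
\begin{equation}\label{sum}
|\pm\xi_1\pm\xi_2\pm\xi_3|\leq\Lambda/100\quad\text{for some }\xi_1\in P,\ \xi_2\in Q',\ \xi_3\in Q''.
\end{equation}

Suppose that $\Lambda\leq16\Lambda_0$. We claim that $P$ is transversal to $Q'$ or to $Q''$. Otherwise $P$ is not the unit block and $\Lambda/4\leq\mu\leq4\Lambda$. Then $|\xi_1|\geq\Lambda/8$, while $\xi_2$ and $\xi_3$ are within $12\cdot2^{-10}\Lambda$ of $\xi_1$. A sum of three signs is never zero, so this contradicts \eqref{sum}. We pair $G_P$ with a function whose block is transversal to $P$, and $\Gamma_{lo}$ with the other one. By \eqref{c1} and \eqref{glo} we get $\tri{\Gamma_{lo}G_P}\les\e\mu^{-\sigma}\Lambda^{-1}$, which we sum in $P$.

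Suppose that $\Lambda\geq32\Lambda_0$. Then \eqref{sum} forces $\Lambda/4\leq\mu\leq4\Lambda$, so $P$ is transversal to the block of frequency $\Lambda_0$. We use \eqref{c2} for this pair, and \eqref{glo} for the function of frequency $\Lambda$. This gives $\e\Lambda^{-1-\sigma}(\tau_\Lambda/\tau_{\Lambda_0})^{1/2}$, as needed.
\end{proof}

The lemma applies to the first term in \eqref{b}. For $b'$ we use \eqref{bc}, together with \eqref{c3} if $\Lambda\leq16\Lambda_0$, and with \eqref{gain} and \eqref{T0} otherwise. We obtain
\[
\Lambda\tri b+\tri c\les\e\theta .
\]
This proves \eqref{rqq} for the terms containing $b_1$, $b_2$ and $c$.

Consider the second order terms. If $\Lambda\geq32\Lambda_0$ then $S_Qv_{Q'}=0$, and \eqref{gain} gives $\lambda\nu\tri h\les\Lambda\tri{\nabla h}\les\e\theta$. If $\Lambda\leq16\Lambda_0$ we write these terms as
\[
\partial_jS_Q\big((h-h_\lambda)^{jk}\partial_kv_{Q'}\big)+[\partial_jS_Q,h_\lambda^{jk}]\partial_kv_{Q'}-(\partial_jh_\lambda^{jk})\partial_kS_Qv_{Q'} .
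\]
We have
\[
h-h_\lambda=\Gamma_1(U^1,\phi+y_{\ll\lambda})\,(U^1-\phi-y_{\ll\lambda}),
\]
and the last factor is a sum of pieces $y_P$ with $\mu>2^{-10}\lambda$. So Lemma~\ref{T1} applies to $\lambda(h-h_\lambda)$, which handles the first term. By the mean value formula and \eqref{av}, the other two contribute at most
$C\lambda\iint|\nabla h_\lambda|v_{Q'}^\sharp w^\sharp$.
Since $\nu\geq\lambda/16$, this is $O(\e[v_{Q'}][w])$ by \eqref{g1} and \eqref{c3}. The proof of \eqref{rqq} is complete.

It remains to obtain the improvement in case (a) when $\lambda\geq32\nu$. If $\nu<K$ then the derivatives of the coefficients are bounded by $C_K$. Hence $\|R_{Q,Q'}\|_{L^2_x}\leq C_K\lambda^{-N-1}\|v_{Q'}\|_{L^2_x}$, and we use $C_KT\leq\e$. If $\nu\geq K$ then $U$ has frequencies $|\xi|\leq2\nu$, and each further derivative costs at most a factor $\nu$:
\[
|\nabla^{j+1}b'|+|\nabla^jc|\les\nu^j(\sqrt\beta+d)d,\qquad|\nabla^{j+1}\Gamma_1(U)|\les\nu^j(\sqrt\beta+d).
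\]
Moreover $\D Y\,v'$ has frequencies $|\xi|\leq\lambda/8$, so in the splitting of Lemma~\ref{T1} only the high frequency part of $\Gamma_1(U)$ contributes. By \eqref{hi}, \eqref{gain} and \eqref{T0} we get $\lambda\tri b+\tri c\les\e(\nu/\lambda)^j$. As above, the same bound follows for $\lambda\nu\tri h$. We take $j=N+1$.

\section{The bilinear estimate}

Finally we prove Theorem~\ref{bil}. The proof uses \eqref{small} and Lemma~\ref{coef}, but not Corollary~\ref{cor}. With norms in $L^\infty L^2$, set
\[
\B=\|v\|^2\|w\|^2+\|v\|^2\I(w)+\I(v)\|w\|^2\leq2\tau_\mu^{-2}[v]^2[w]^2 .
\]
It suffices to show that $\|v^\sharp w^\sharp\|_{L^2_{t,x}}^2\les\mu^{n-1}\lambda^{-1}\B$ for transversal blocks, and that $\|v^\sharp\|_{L^4_{t,x}}^4\les\lambda^{n-1}\B$ when $w=v$ and $\tilde u=u$. If $\lambda\leq K$, both follow from $\|v^\sharp w^\sharp\|_{L^2_{t,x}}^2\les T\mu^n\B$ and $T\leq K^{-2}$. So let $\lambda>K$. We give the computation for scalar $v,w$; in general one sums over the components.

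Write $g=g_\lambda$, $\partial^j=g^{jk}\partial_k$ and $f=L_\lambda v$. Define
\[
\rho=|v|^2,\qquad J^j=\Im(\bar v\partial^jv),\qquad \Sigma^{jk}=2\Re(\partial^jv\,\overline{\partial^kv})-\tfrac12\partial^k\partial^j\rho .
\]
A direct computation gives
\[
\partial_t\rho+2\partial_jJ^j=2\Im(\bar vf),\qquad
\partial_tJ^j+\partial_k\Sigma^{jk}=\Re(\bar f\partial^jv-\bar v\partial^jf)+e^j,
\]
where
\[
e^j=\partial_tg^{jk}\Im(\bar v\partial_kv)+\Re\big(\bar v\,[\partial^j,\partial_k\partial^k]v\big).
\]
By \eqref{g2} and \eqref{av} we have $\|e\|_{L^1_{t,x}}\les\lambda(\|v\|^2+\I(v))$. We use tildes for the corresponding quantities associated with $w$ and its metric $\tilde g=\tilde g_\mu$. These are evaluated at a second point $x'$.

Let $a(z)=\mu^{-1}\la\mu z\ra$ and $\zeta(z)=\mu\la\mu z\ra^{-3}$. Then
\begin{equation}\label{a}
\nabla^2a\geq\zeta I,\qquad|\nabla^ja|\les\mu^{j-1}\ \ (j\geq1),\qquad|\nabla^4a|\les\mu^2\zeta .
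\end{equation}
Subscripts on $a$ denote derivatives, and $a,\zeta$ are evaluated at $x-x'$. The interaction functional is
\[
\mathcal M(t)=\iint a_j\,(J^j\tilde\rho-\rho\tilde J^j)\,dxdx' .
\]
It satisfies $|\mathcal M|\les\lambda\B$ and
\[
\mathcal M'(t)=\iint a_{jk}\big(\Sigma^{jk}\tilde\rho+\rho\tilde\Sigma^{jk}-4J^j\tilde J^k\big)dxdx'+\text{source terms}.
\]
In the source terms we integrate by parts to remove the derivatives from $f$ and $\tilde f$. Since $|\nabla g|+|\nabla\tilde g|\les\lambda$, their total integral in time is $O(\lambda\B)$.

Let $W^j=\partial^j_x+\tilde\partial^j_{x'}$ and $G^j=W^j(v(x)\bar w(x'))$. Using $\bar v\partial^jv=\frac12\partial^j\rho+iJ^j$ and the analogous formula for $w$, the main integrand equals
\begin{equation}\label{pv}
2a_{jk}G^j\overline{G^k}-\tfrac12a_{jk}W^jW^k(\rho\tilde\rho).
\end{equation}
On functions of $z=x-x'$ the vector field $W^j$ acts as $(g^{jl}(x)-\tilde g^{jl}(x'))\partial_{z_l}$. After two integrations by parts, the second term in \eqref{pv} becomes $\rho\tilde\rho$ times a function bounded by a constant times
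\[
\mu^2\zeta|g-\tilde g|^2+\mu^2(|\nabla g|+|\nabla\tilde g|)+\mu\big(|\nabla^2g|+|\nabla g|^2+|\nabla^2\tilde g|+|\nabla\tilde g|^2\big).
\]
By \eqref{g2}, all but the first of these terms contribute $O(\lambda\B)$. For the first term in \eqref{pv} we use \eqref{a}, the bound $g\geq c_0$, and the identity
\[
G=g(x)(\nabla_x+\nabla_{x'})(v\bar w)+(\tilde g(x')-g(x))\,v\nabla\bar w .
\]
With $w^z(x)=w(x-z)$, integration in time now yields
\begin{equation}\label{mor}
\int\zeta(z)\|\nabla(v\bar w^z)\|_{L^2_{t,x}}^2dz\les\lambda\B+\mathcal R,
\end{equation}
where
\[
\mathcal R=\mu^2\iiint\zeta\,|g(x)-\tilde g(x')|^2|v(x)|^2w^\sharp(x')^2\,dxdx'dt .
\]

\medskip
{\bf Case 1: $P$ and $Q$ are transversal.} Let
\[
\mathcal J=\int\zeta(z)\|v\bar w^z\|_{L^2_{t,x}}^2dz,
\]
which is finite. The product $v\bar w^z$ has frequencies $|\xi|\gtrsim\lambda$, so the left side of \eqref{mor} is $\gtrsim\lambda^2\mathcal J$. The function $\phi$ is bounded in $C^{1/2}$ uniformly in $K$. Together with \eqref{small}, this gives
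\[
|g(x)-\tilde g(x')|^2\les\e^2+\min(1,|x-x'|).
\]
We split $\mathcal R$ at $|x-x'|=r_0$. In the inner region we use $k_\mu*\zeta\les\zeta$, and in the outer region $\mu^2\zeta\leq r_0^{-3}$. Then
\[
\mathcal R\les(\e^2+r_0)\mu^2\mathcal J+r_0^{-3}\B .
\]
For a fixed small $r_0$ and large $K$ the first term is absorbed, so $\mathcal J\les\lambda^{-1}\B$. Since $k_\lambda*k_\mu\les\mu^{n-1}\zeta$, we conclude that
\[
\|v^\sharp w^\sharp\|_{L^2_{t,x}}^2\les\mu^{n-1}\mathcal J\les\mu^{n-1}\lambda^{-1}\B .
\]

\medskip
{\bf Case 2: $w=v$ and $\tilde u=u$.} Now $\mu=\lambda$ and $\lambda^2|z|^2\zeta(z)\leq\lambda$, so \eqref{g3} gives $\mathcal R\les\lambda\B$. At each time we split $v\bar v^z$ at frequency $\lambda^{1/2}$, and estimate the low frequency part by Bernstein's inequality from $L^1$. This gives
\[
\|v\bar v^z\|_{L^2_x}^2\les\lambda^{-1}\|\nabla(v\bar v^z)\|_{L^2_x}^2+\lambda^{\frac n2}\|v\|_{L^2_x}^4 .
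\]
We integrate in time and against $k_\lambda(z)$. This kernel has bounded integral and is at most $\lambda^{n-1}\zeta(z)$. By \eqref{mor},
\[
\|v^\sharp\|_{L^4_{t,x}}^4\les\int k_\lambda(z)\|v\bar v^z\|_{L^2_{t,x}}^2dz\les(\lambda^{n-1}+\lambda^{\frac n2})\B .
\]
Since $n\geq2$, the right side is $O(\lambda^{n-1}\B)$. This completes the proof of Theorem~\ref{bil}, and with it the proof of Theorem~\ref{main}.

\end{document}
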